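# The frequency and location of extreme values of the zeta-function

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper concerns how often, and where, $|\zeta(\frac12+it)|$ is very large. All three of our theorems are unconditional. Put
$$\mathcal S(V)=\{t\in\mathbb R:\ |\zeta(\tfrac12+it)|\ge e^V\}.$$

**Theorem 1.** *Fix $\epsilon>0$. Let $T\to\infty$ and $V/\log\log T\to\infty$, and suppose that $(1+\epsilon)V^2\log V\le \log H\le\log T$. Then*
$$\operatorname{meas}\big(\mathcal S(V)\cap[T,T+H]\big)\ge H\exp\Bigg(-(1+o(1))\frac{V^2}{2+\log\frac{\log H}{V^2\log V}}\Bigg).$$

Values of size $\exp(c\sqrt{\log t/\log\log t})$ were found by H.L. Montgomery [11] on the Riemann hypothesis, and by R. Balasubramanian and K. Ramachandra [4] unconditionally. With his resonance method, K. Soundararajan [13] obtained $c=1+o(1)$ in every interval $[T,2T]$. He also proved that
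$$\operatorname{meas}\big(\mathcal S(V)\cap[T,2T]\big)\gg\frac{T}{(\log T)^4}\exp\Bigg(-\frac{10V^2}{\log\frac{\log T}{8V^2\log V}}\Bigg)$$
for $3\le V\le\frac15\sqrt{\log T/\log\log T}$. The case $H=T$ of Theorem 1 replaces the constant $10$ by $1+o(1)$, and the constant $\frac15$ by any number below $\sqrt2$.

When $V=(\log T)^{o(1)}$ our lower bound for $[T,2T]$ reads
$$T\exp\Big(-(1+o(1))\frac{V^2}{\log\log T}\Big),\tag{1}$$
which is the Gaussian tail suggested by Selberg's central limit theorem. For $V\sim\alpha\log\log T$ with $\alpha$ fixed, a Gaussian lower bound was recently proved by L.-P. Arguin and N. Creighton [3], following work of Arguin and E. Bailey [2]. Theorem 1 treats the larger values of $V$. On the Riemann hypothesis its constant $1$ is best possible, since (1) is then also an upper bound when $V=o(\log\log T\log\log\log T)$; see [14].

Still larger values are known if their position is left free. Building on C. Aistleitner's long resonators [1], A. Bondarenko and K. Seip [5], [6] showed that for fixed $0\le\beta<1$
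$$\max_{T^\beta\le t\le T}|\zeta(\tfrac12+it)|\ge e^{c\mathcal L(T)},\qquad \mathcal L(T)=\sqrt{\frac{\log T\,\log\log\log T}{\log\log T}},$$
with some $c>0$. R. de la Bretèche and G. Tenenbaum [7] obtained every $c<\sqrt{2(1-\beta)}$. Our next result carries the measure estimate up to this size. For a suitable absolute constant $C$, put
$$\Psi(V)=\frac{V^2\log V}{\log\log V-C}.$$

**Theorem 2.** *If $T$ is large, $V\ge(\log\log T)^2$ and $\Psi(V)\le\log T$, then*
$$\operatorname{meas}\big(\mathcal S(V)\cap[0,T]\big)\ge Te^{-\Psi(V)}.$$
*In particular, for fixed $0<c<\sqrt2$ we have $|\zeta(\frac12+it)|\ge e^{c\mathcal L(T)}$ on a subset of $[0,T]$ of measure at least $T^{1-c^2/2-o(1)}$.*

Long resonators require a weight with non-negative Fourier transform. Such a weight cannot be supported in $[T,2T]$; see the discussion in [15]. We can nevertheless place these values in most dyadic intervals.

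**Theorem 3.** *Let $X$ be large and $V\ge(\log\log X)^2$. Then*
$$\operatorname{meas}\big(\mathcal S(V)\cap[T,2T]\big)\ge Te^{-\Psi(V)}$$
*for all $T\in[1,X]$ outside a set $\mathcal E$ with $\int_{\mathcal E}dT/T\le\Psi(V)$. In particular, for fixed $0<c<\sqrt2$,*
$$\max_{T\le t\le2T}|\zeta(\tfrac12+it)|\ge\exp\Bigg(c\sqrt{\frac{\log T\,\log\log\log T}{\log\log T}}\Bigg)\tag{2}$$
*outside a set of $T$ of upper logarithmic density at most $c^2/2$.*

Thus, on a set of $T$ of logarithmic density one, the constant $1+o(1)$ in Soundararajan's bound for the maximum may be replaced by any function that is $o(\sqrt{\log\log\log T})$. Theorem 3 also contains the bound of [7], because for $c^2/2<1-\beta$ the exceptional set cannot cover $[X^\beta,X/2]$.

We have not proved (2) for every large $T$, nor improved the constant $\sqrt2$ for the maximum over $[0,T]$. D.W. Farmer, S.M. Gonek and C.P. Hughes [9] conjecture that this maximum is much larger. For $V=(\log T)^a$ their model also suggests the constant $1/(1-a)$ in (1), where Theorem 1 gives $1/(1-2a)$.

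In [13] the resonator $R$ is removed from the final inequality by means of its fourth moment. For Theorem 1 we instead bound $R$ pointwise on a set carrying nearly all the mass of $R^2$. This is the change of measure familiar from large deviations. Other versions of it appear in [3] and, to the right of the critical line, in work of Z. Dong, Q. Yang, S. Zhao and G.-L. Zhou [8]. Our resonators are supported on ratios of integers, as in the extremal sets of [7].

For Theorems 2 and 3 we prove a resonance inequality valid for every measure with non-negative Fourier transform. It uses weights modelled on those of [5], together with an eigenvector argument from coding theory [10], [12]. Measure estimates of the type of Theorem 2 for $\sigma>\frac12$ are in [1] and [8], and [8] also truncates resonators by entropy, as we do. Theorem 3 comes from applying the inequality to the differences of a Cantor-like set built inside the exceptional intervals.

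## 2. The Gaussian lower bound: Proof of Theorem 1

Throughout the paper we work with the short Dirichlet polynomial
$$A(t)=A_Y(t)=\sum_{n\le Y^2}\frac{e^{-n/Y}}{n^{1/2+it}}.$$
The following lemma transfers its large values to $\zeta$.

**Lemma 2.1.** *Let $X$ be large, $2\le Y\le X$ and $e^V\ge\log X$. Suppose that $|A_Y(t)|\ge e^V\log^2X$ on a measurable set $\mathcal A\subset[\log^2X,2X]$. Then the points of $\mathcal S(V)$ within distance $3\log X$ of $\mathcal A$ form a set of measure at least $\operatorname{meas}(\mathcal A)/\log^5X$.*

*Proof.* Put $F(u)=\zeta(\frac12+iu)$ and
$$D_N(t)=\sum_{n\ge1}\frac{e^{-n/N}}{n^{1/2+it}}=\frac1{2\pi i}\int_{(1)}\zeta(\tfrac12+it+w)\Gamma(w)N^w\,dw.$$
Let $2\le N\le X^3$ and $\frac12\log^2X\le t\le3X$. Subtract the formula for $D_1(t)=O(1)$, which removes the pole at $w=0$, and move the line to $\operatorname{Re}w=0$. The pole of $\zeta$ contributes $O(\sqrt N e^{-t})$, so that
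$$D_N(t)=\int_{\mathbb R}F(u)K_N(u-t)\,du+O(1),\qquad K_N(h)=\frac{\Gamma(1+ih)}{2\pi}\int_0^{\log N}e^{ihv}\,dv.\tag{3}$$
Here $K_N(h)\ll e^{-|h|}\log X$ and $K_N'(h)\ll e^{-|h|}\log^2X$. We have $A_Y(t)=D_Y(t)+O(1)$. Moving the original integral to $\operatorname{Re}w=-\frac12$ shows also that $D_{X^3}(t)=F(t)+O(1)$.

Given $t\in\mathcal A$, let $u_0$ maximize $|F(u)|e^{-|u-t|/2}$. By (3) with $N=Y$ the maximum is at least $2e^V$. Since $F(u)\ll(1+|u|)^{1/2}$, it follows that $|u_0-t|\le2\log X$. Maximality also gives $|F(u)|\le|F(u_0)|e^{|u-u_0|/2}$ for all $u$. Hence (3) with $N=X^3$ yields
$$F(v)-F(u_0)\ll1+\frac{|F(u_0)|}{\log X}\qquad\text{for }|v-u_0|\le(\log X)^{-3},$$
and all these $v$ lie in $\mathcal S(V)$. Thus $\mathcal S(V)$ meets $[t-3\log X,t+3\log X]$ in measure at least $(\log X)^{-3}$. Integrating over $t\in\mathcal A$ proves the lemma. ∎

We may assume that $\epsilon\le\frac1{10}$. As $\epsilon$ may be decreased at will, it suffices to prove Theorem 1 with $1+\epsilon$ in place of $1+o(1)$. Set $\delta=\epsilon/20$. In the rest of this section constants may depend on $\epsilon$.

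By a *polynomial* we mean a finite sum $P(t)=\sum_q c_P(q)q^{it}$ over positive rationals. Its *height* is the largest value of $ab$ among the reduced fractions $q=a/b$ that occur. Put $\mathbb EP=c_P(1)$. This is the expectation of $P$ when the angles $\theta_p=t\log p$ are replaced by independent uniform angles. Write $P\prec Q$ if $|c_P(q)|\le c_Q(q)$ for every $q$. This relation is preserved by products, and it implies $|\mathbb EP|\le\mathbb EQ$.

Fix a smooth $\Phi\ge0$ of integral $1$, supported in $[\frac14,\frac34]$, and write
$$\langle f\rangle=\frac1H\int_{\mathbb R}f(t)\,\Phi\Big(\frac{t-T}H\Big)dt.$$
For $a\ne b$ we have $|\log(a/b)|\gg(ab)^{-1/2}$. So if $P$ has height at most $H^{2-\delta}$ and $\sum|c_P(q)|\le H^{10}$, the rapid decay of $\hat\Phi$ gives
$$\langle P\rangle=\mathbb EP+O(1/H).\tag{4}$$

We now choose the resonator. Put $\Delta=\log H/((1+\epsilon)V^2\log V)\ge1$, and define $L\ge0$ by
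$$\frac{(1+L)^2}{L+\frac12}=2+\log\Delta,\qquad\text{that is,}\qquad\log\Delta=L-\frac L{2L+1}.$$
Then $e^L\le2\Delta$. Since $2-e^{-L}\le1+L$ and $\log(1+L)\ge L/(2L+1)$, we also have
$$\frac{2e^L-1}{(1+L)^2}\le\frac{e^L}{1+L}\le\Delta.\tag{5}$$
Let $y=V^2\log V$, $\log x=e^L\log y$ and $k=(1+2\delta)V/(1+L)$. For primes $y<p\le x^{1/\delta}$ set
$$r_p=\frac k{\sqrt p}\min\Big(1,\frac{\log x}{\log p}\Big),\qquad d_p=\lceil\log p\rceil.$$
Unless otherwise indicated, sums and products over $p$ are restricted to this range. Uniformly in it,
$$r_p=o(1),\qquad d_p\ll(\log H)/V^2.\tag{6}$$
Mertens' estimates give
$$G:=\sum_p\frac{r_p}{\sqrt p}=k(L+1-\delta+o(1)),\qquad I:=\sum_pr_p^2=k^2\Big(L+\frac{1-\delta^2}2+o(1)\Big),$$
and $\sum_pr_p^2\log p\le k^2(2e^L-1)\log y$. With (5), these imply that for large $T$
$$\Big(1+\frac\delta2\Big)V\le G\le2V,\qquad I\le\frac{(1+2\delta)^2V^2}{2+\log\Delta},\qquad\frac12\sum_pr_p^2d_p\le(1-3\delta)\log H.\tag{7}$$
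Moreover $I\gg V^2/(1+L)\gg V^2/\log\log T$, so that $V=o(I)$.

Define
$$Q(t,z)=\prod_p\big(1+z^{d_p}r_p\cos\theta_p\big)=\sum_{j\ge0}R_j(t)z^j,\qquad R(t)=\sum_{j\le(1-\delta)\log H}R_j(t),$$
and write $Q(t)=Q(t,1)$. The resonator $R$ is real, has height at most $H^{1-\delta}$, and satisfies $R\prec Q$. Its coefficients lie in $[0,1]$, so their sum is at most $H^2$. Put
$$\Pi=\mathbb EQ^2=\prod_p(1+r_p^2/2)=e^{(1/2+o(1))I}.$$
Finally, take $A=A_Y$ with $Y=H^{\delta/10}$.

**Lemma 2.2.** *For large $T$,*
$$\langle R^2\rangle\le2\Pi,\qquad\langle R^2|A|^2\rangle\le\Pi e^{5V},\qquad|\langle R^2A\rangle|\ge\Pi e^{(1+\delta/3)V}.$$

*Proof.* Formula (4) applies to all three means, and the first bound follows from $R\prec Q$. For the second, majorize $A$ by the Euler product over all primes up to $Y^2$. By (6) these include the primes of the resonator. Since
$$|1-p^{-1/2}e^{i\theta}|^{-2}=(1-1/p)^{-1}\sum_{j\in\mathbb Z}p^{-|j|/2}e^{ij\theta},$$
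we obtain
$$\mathbb E\,Q^2|A|^2\ll\log Y\prod_p\Big(1+\frac{r_p^2}2+\frac{2r_p}{\sqrt p}+\frac{r_p^2}{2p}\Big)\le\Pi e^{(4+o(1))V}.\tag{8}$$
This proves the second bound.

For the third we first replace $R$ by $Q$. Let $h$ be multiplicative and supported on square-free products of our primes, with $h(p)=r_p/(\sqrt p\,(1+r_p^2/2))$. Dropping non-negative terms gives $\mathbb E\,Q^2A\ge e^{-1}\Pi\sum_{n\le Y}h(n)$. Now
$$\sum_nh(n)\log n\le\prod_p(1+h(p))\sum_ph(p)\log p,$$
and the last sum is $o(\log Y)$ by (6) and (7). The terms $n>Y$ therefore form a proportion $o(1)$ of $\sum_n h(n)$, and
$$\mathbb E\,Q^2A\gg\Pi\prod_p(1+h(p))=\Pi e^{(1+o(1))G}.\tag{9}$$

It remains to estimate the effect of truncation. Take $\alpha=cV^2/\log H$, with $c>0$ so small that $\alpha d_p\le\delta$ for all $p$. Then $e^{\alpha d_p}-1\le(1+\delta)\alpha d_p$. The $R_j$ are orthogonal, so Rankin's trick and (7) give
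$$\mathbb E(Q-R)^2\le H^{-\alpha(1-\delta)}\prod_p\Big(1+\frac{r_p^2}2e^{\alpha d_p}\Big)\le\Pi H^{-\alpha(1-\delta)+\alpha(1+\delta)(1-3\delta)}\le\Pi e^{-c\delta V^2}.$$
Since $(Q^2-R^2)A\prec2(Q-R)QA$, Cauchy's inequality and (8) show that $|\mathbb E(Q^2-R^2)A|\le\Pi$. The third bound now follows from (9) and (7). ∎

The next lemma is the step that produces the sharp constant.

**Lemma 2.3.** *Let $\mathcal B$ be the set of $t$ with $R(t)^2>\Pi e^{(1+3\delta)I}$. For large $T$ we have $\langle R^2\mathbf 1_{\mathcal B}\rangle\le\Pi e^{-4V}$.*

*Proof.* For $|z|=1$ put $c_p=\operatorname{Re}z^{d_p}$. Expanding each logarithm to second order, and using $\sum r_p^3=o(I)$, we find uniformly in $t$ and $z$ that
$$\log|Q(t,z)|=Z(t,z)-\tfrac14I+o(I),$$
where
$$Z(t,z)=\sum_p\Big(c_pr_p\cos\theta_p+\tfrac14(1-2c_p^2)r_p^2\cos2\theta_p+\tfrac12(1-c_p^2)r_p^2\Big).$$
Cauchy's estimate for the coefficients $R_j$ gives $|R(t)|\le(1+\log H)\max_{|z|=1}|Q(t,z)|$. Since $\Pi=e^{(1/2+o(1))I}$ and $\log\log H=o(I)$, it follows that
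$$\max_{|z|=1}Z(t,z)\ge(1+\delta)I\qquad\text{for }t\in\mathcal B.\tag{10}$$

Fix $z$. We have $Z\prec Z^*$, where
$$Z^*=\sum_p\Big(|c_p|r_p\cos\theta_p+\tfrac14r_p^2\cos2\theta_p+\tfrac12(1-c_p^2)r_p^2\Big).$$
Give the angles the probability density $Q^2/\Pi$. They remain independent, and the means of $\cos\theta_p$ and $\cos2\theta_p$ lie in $[0,r_p]$ and $[0,r_p^2]$ respectively. Because $|c|+\frac12(1-c^2)\le1$, the mean of $Z^*$ lies between $0$ and $(1+o(1))I$.

The $p$-th summand of $Z^*$ is $O(r_p)$. By Hoeffding's inequality, $Z^*$ therefore differs from its mean by $O(\sqrt{mI})$ in $L^{2m}$ norm. Choosing $m=\lceil5V/\delta\rceil=o(I)$, we obtain
$$\mathbb E\,R^2Z^{2m}\le\mathbb E\,Q^2(Z^*)^{2m}\le\Pi\big((1+o(1))I\big)^{2m},$$
uniformly in $z$. By (6), both the height of $Z^{2m}$ and the sum of the moduli of its coefficients are $H^{o(1)}$. Hence (4) gives the same bound for $\langle R^2Z^{2m}\rangle$.

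As a function of $z$, the quantity $Z^{2m}$ is a non-negative trigonometric polynomial of degree at most $4m\max d_p\le\log H$. Its maximum on the circle is thus at most $2\log H+1$ times its mean. Averaging over $z$ and using (10), we conclude that
$$\langle R^2\mathbf 1_{\mathcal B}\rangle\le(2\log H+1)\,\Pi\Big(\frac{1+o(1)}{1+\delta}\Big)^{2m}\le\Pi e^{-\delta m}\le\Pi e^{-4V}.\qquad∎$$

*Proof of Theorem 1.* Let $\mathcal A$ be the set of $t\in[T+\frac H4,T+\frac{3H}4]$ with $|A(t)|\ge e^V\log^2T$. The points outside $\mathcal A$ contribute at most $2\Pi e^V\log^2T$ to $\langle R^2|A|\rangle$. Lemma 2.2 therefore gives $\langle R^2|A|\mathbf 1_{\mathcal A}\rangle\ge\Pi e^V$, and then, by Cauchy's inequality, $\langle R^2\mathbf 1_{\mathcal A}\rangle\ge\Pi e^{-3V}$.

By Lemma 2.3 at least half of this mass lies outside $\mathcal B$. Hence
$$\operatorname{meas}(\mathcal A)\gg H\exp\big(-3V-(1+3\delta)I\big).$$
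Since $H/4\ge3\log T$, Lemma 2.1 with $X=T$ yields
$$\operatorname{meas}\big(\mathcal S(V)\cap[T,T+H]\big)\ge He^{-(1+4\delta)I}.$$
Finally, $2+\log\frac{\log H}{V^2\log V}\le(1+\frac\epsilon2)(2+\log\Delta)$ and $(1+4\delta)(1+2\delta)^2(1+\frac\epsilon2)\le1+\epsilon$. The bound for $I$ in (7) completes the proof. ∎

## 3. Resonance for positive definite measures: Proof of Theorem 2

Call a probability measure $\nu$ on $\mathbb R$ *positive definite* if $\int e^{it\xi}d\nu(t)\ge0$ for all real $\xi$. For such a measure, every polynomial $P$ with non-negative coefficients satisfies $\int P\,d\nu\ge\mathbb EP$. From now on all implied constants are absolute.

**Proposition 3.1.** *There is an absolute constant $C_0$ with the following property. If $W$ is large, $Y=\exp(W^{3/2})$, and $\nu$ is any positive definite probability measure, then*
$$\nu\{t:\ |A_Y(t)|\ge e^W\}\ge\exp\Big(-\frac{W^2\log W}{\log\log W-C_0}\Big).$$

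We first put this in the form needed for both remaining theorems. Take $C=C_0+1$ in the definition of $\Psi$. Let $X$ be large, $V\ge(\log\log X)^2$ and $\Psi(V)\le\log X$. Choose $W=V+2\log\log X=V+O(\sqrt V)$. Then $Y\le X$, and
$$\frac{W^2\log W}{\log\log W-C_0}\le\Psi(V)-V^2.$$
The set $\mathcal A=\{t:|A_Y(t)|\ge e^V\log^2X\}$ is symmetric about $0$, and for every positive definite $\nu$ it satisfies
$$\nu(\mathcal A)\ge e^{-\Psi(V)}\log^{20}X.\tag{11}$$

*Proof of Theorem 2.* Take $X=T$, and let $\nu$ be the distribution of the difference of two independent uniform points of $[0,T/2]$. It is positive definite and has density at most $2/T$. By (11),
$$\operatorname{meas}(\mathcal A\cap[0,T/2])\ge\tfrac14Te^{-\Psi(V)}\log^{20}T.$$
As $Te^{-\Psi(V)}\ge1$, removing $[0,\log^2T]$ leaves at least half of this. Lemma 2.1 gives the first assertion. The second follows because
$$\Psi(c\mathcal L(T))=(c^2/2+o(1))\log T.\tag{12}$$
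∎

*Proof of Proposition 3.1.* Write $\operatorname{Re}A(t)=\sum_qa(q)q^{it}$. Then $a(q)=a(1/q)\ge0$, and $a(n)\ge1/(2e\sqrt n)$ for integers $1\le n\le Y$.

Let $\mathcal M$ be a finite set of positive rationals, and let $\Lambda$ be the largest eigenvalue of the symmetric matrix $(a(q/q'))_{q,q'\in\mathcal M}$. As the entries are non-negative, $\Lambda$ has a non-negative unit eigenvector $g$. Take the resonator $R(t)=\sum_{q\in\mathcal M}g(q)q^{it}$.

The coefficient of $q^{it}$ in $(\operatorname{Re}A-\Lambda)R$ vanishes for $q\in\mathcal M$ and is non-negative for other $q$. So $(\operatorname{Re}A-\Lambda)|R|^2$ has non-negative coefficients, and its integral against $\nu$ is non-negative. We also have $\int|R|^2d\nu\ge1$, $|R|^2\le|\mathcal M|$ and $|A|\le Y^2$. Therefore
$$\frac\Lambda2\le\int\Big(\operatorname{Re}A-\frac\Lambda2\Big)|R|^2d\nu\le Y^2|\mathcal M|\;\nu\Big\{\operatorname{Re}A\ge\frac\Lambda2\Big\}.$$
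Since $\log Y=W^{3/2}$, it is now enough to find $\mathcal M$ with
$$\Lambda\ge2e^W,\qquad\log|\mathcal M|\le\frac{W^2\log W}{\log\log W-O(1)}.\tag{13}$$

Put $\lambda=2W\log W/(\log\log W-C_1)$, where the constant $C_1$ will be chosen below, and let $\ell=2\log\lambda$. In this proof $p$ runs over the primes in $(e\lambda^2,\lambda^4]$, and
$$j_p=\log\frac p{\lambda^2},\qquad r_p=\frac\lambda{j_p\sqrt p},\qquad w_p=\log\frac4{r_p^2}=j_p+2\log j_p+\log4.$$
For positive decreasing $\phi$, Mertens' theorem gives
$$\sum_p\frac{\phi(j_p)}p=\int_1^\ell\frac{\phi(j)}{j+\ell}\,dj+O\Big(\frac{\phi(1)}\ell\Big).$$
Hence
$$G:=\sum_p\frac{r_p}{\sqrt p}=\frac\lambda\ell(\log\ell+O(1)),\qquad J:=\sum_p\Big(\frac{r_p^2}2+\frac{r_p}{\sqrt p}\Big)w_p=\frac{\lambda^2}{2\ell}(\log\ell+O(1)),$$
and also
$$\sum_pr_p^2\ll\frac{\lambda^2}\ell,\qquad\sum_p\Big(\frac{r_p^3}{\sqrt p}+\frac{r_p^2}p\Big)\ll\frac\lambda\ell.\tag{14}$$

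Let $f(q)$ be the coefficient of $q^{it}$ in $\prod_p(1+r_p\cos(t\log p))$. On its support, $f(q)^2=\exp(-\sum w_p)$, the sum being over the primes occurring in $q$. Moreover $\Pi:=\sum_qf(q)^2=\prod_p(1+r_p^2/2)$. Define
$$\mathcal M=\{q:\ f(q)^2\ge e^{-(1+1/\ell)J}\}.$$
Then
$$\log|\mathcal M|\le\log\Pi+(1+1/\ell)J=\frac{\lambda^2}{2\ell}(\log\ell+O(1)).\tag{15}$$

To bound $\Lambda$ from below, give the pair $(q,n)$, with $n$ a square-free integer, the weight $f(q)f(qn)/\sqrt n$. This weight factors over primes. According to the exponents of $p$ in $(q,n)$, the local factor is

- $1$ for $(0,0)$;
- $r_p^2/4$ for each of $(1,0)$ and $(-1,0)$;
- $r_p/(2\sqrt p)$ for each of $(0,1)$ and $(-1,1)$.

Dividing by $\Pi'=\prod_p(1+r_p^2/2+r_p/\sqrt p)$ gives a probability distribution on pairs.

The sum of $w_p$ over the primes with exponents other than $(0,0)$ has mean at most $J$. By Markov's inequality it is at most $(1+1/\ell)J$ with probability at least $1/(\ell+1)$. In that event both $q$ and $qn$ lie in $\mathcal M$. The mean of $\log n$ is at most $2\ell G\ll\ell W$, so the event $n>Y$ has probability $o(1/\ell)$. It follows that
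$$\Lambda\Pi\ge\sum_{q,q'\in\mathcal M}f(q)f(q')a(q'/q)\gg\frac{\Pi'}\ell.$$
By (14), this gives $\log\Lambda\ge G-O(\lambda/\ell)$.

Now $\ell=2\log W+O(\log\log W)$, so
$$\log\Lambda\ge W\,\frac{\log\log W-O(1)}{\log\log W-C_1},$$
where the $O(1)$ is independent of $C_1$ once $W$ is large. Fixing $C_1$ large enough gives the first part of (13). The second part follows on inserting the value of $\lambda$ in (15). ∎

## 4. Extreme values in dyadic intervals: Proof of Theorem 3

A single dyadic interval supports no positive definite measure. We show that a union of many such intervals, together with its reflection, supports one apart from a small atom at the origin.

**Lemma 4.1.** *Let $0<a_1\le b_1\le a_2\le\dots\le a_s\le b_s$. There is a finite set $\mathcal D\subset\mathbb R$, all of whose positive differences lie in $\bigcup_i[a_i,b_i]$, with*
$$|\mathcal D|\ge\prod_{i\le s}\frac{b_i}{2a_i}.$$

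*Proof.* Put $P_i=\prod_{j\le i}b_j/(2a_j)$. We construct sets $\mathcal D_i$ whose positive differences lie in the first $i$ intervals, and whose diameters $\rho_i$ satisfy
$$\rho_i\le b_i,\qquad|\mathcal D_i|\ge(1+\rho_i/b_i)P_i.$$
Start from $\mathcal D_0=\{0\}$ and $b_0=a_1$. Given $\mathcal D_{i-1}$, let $\tau=a_i+\rho_{i-1}\le2a_i$ and $n=\lfloor(a_i+b_i)/\tau\rfloor\ge1$. Set
$$\mathcal D_i=\mathcal D_{i-1}+\{0,\tau,\dots,(n-1)\tau\}.$$
Points in different translates are at least $a_i$ apart, and $\rho_i=n\tau-a_i\le b_i$. So every new positive difference lies in $[a_i,b_i]$.

Further, $n\tau>a_i+b_i-\tau\ge b_i-a_i$, which gives $2n\tau\ge b_i+\rho_i$. Since $b_{i-1}\le a_i$, we conclude that
$$|\mathcal D_i|=n|\mathcal D_{i-1}|\ge\frac{n\tau}{a_i}P_{i-1}\ge\frac{b_i+\rho_i}{2a_i}P_{i-1}=\Big(1+\frac{\rho_i}{b_i}\Big)P_i.\qquad∎$$

*Proof of Theorem 3.* Write $\Psi=\Psi(V)$. We may suppose that $\Psi\le\log X$, since otherwise the first assertion is trivial. Thus (11) is available.

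Let $\mathcal E$ be the set of $T\in[1,X]$ for which $\operatorname{meas}(\mathcal S(V)\cap[T,2T])<Te^{-\Psi}$, and put $E=\int_{\mathcal E}dT/T$. The set $\mathcal E$ is relatively open. So it contains a finite union $\mathcal K$ of closed subintervals of $[\log^3X,X]$ with
$$\int_{\mathcal K}\frac{dT}T\ge E-3\log\log X-1.$$
Write $\mathcal U=\bigcup_{T\in\mathcal K}[T,2T]$ as a disjoint union of intervals $[a_i,b_i]$, $1\le i\le s$, in increasing order. Each has $b_i\ge2a_i$, so $s\le2\log X$. Since $\mathcal K\subset\bigcup_i[a_i,b_i/2]$, we have
$$\prod_{i\le s}\frac{b_i}{2a_i}\gg\frac{e^E}{\log^3X}.\tag{16}$$

For any $M>0$, the set $\mathcal U\cap[M,2M]$ is covered by at most two intervals $[T,2T]$ with $T\in\mathcal K$. One takes the largest such $T$ in $[M/2,M]$ and the smallest in $[M,2M]$, when they exist. Therefore
$$\operatorname{meas}\big(\mathcal S(V)\cap\mathcal U\cap[M,2M]\big)\le3Me^{-\Psi}.\tag{17}$$

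Put $\kappa=1+1/\log X$ and $\mathcal U'=\bigcup_i[\kappa a_i,b_i/\kappa]$. Every point within $3\log X$ of $\mathcal U'$ belongs to $\mathcal U$. With $\mathcal A$ as in (11), apply Lemma 2.1 to $\mathcal A\cap\mathcal U'\cap[M,2M]$. The points it produces lie in $\mathcal S(V)\cap\mathcal U\cap[M/2,4M]$, so (17) gives
$$\operatorname{meas}\big(\mathcal A\cap\mathcal U'\cap[M,2M]\big)\ll Me^{-\Psi}\log^5X.$$
Summing over dyadic $M$, we obtain
$$\int_{\mathcal A\cap\mathcal U'}\frac{dt}t\ll e^{-\Psi}\log^6X.\tag{18}$$

Now apply Lemma 4.1 to the intervals $[\kappa a_i,b_i/\kappa^2]$. Since $\kappa^{3s}\ll1$, the resulting set satisfies $|\mathcal D|\gg e^E/\log^3X$ by (16).

Let $\nu$ be the distribution of $\kappa^u(d-d')$, where $d$ and $d'$ are uniform on $\mathcal D$, $u$ is uniform on $[0,1]$, and all three are independent. The Fourier transform of $\nu$ is
$$\int_0^1\Big|\frac1{|\mathcal D|}\sum_{d\in\mathcal D}e^{i\xi\kappa^ud}\Big|^2du\ge0,$$
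so $\nu$ is positive definite.

The event $d=d'$ has probability $1/|\mathcal D|$. For fixed $d\ne d'$, the point $\kappa^u|d-d'|$ lies in $\mathcal U'$ and has density at most $1/(t\log\kappa)$ at $t$. Combining (11) and (18), we find
$$e^{-\Psi}\log^{20}X\le\nu(\mathcal A)\le\frac1{|\mathcal D|}+O\big(e^{-\Psi}\log^7X\big).$$
Thus $|\mathcal D|\le2e^\Psi/\log^{20}X$. Comparing this with the lower bound for $|\mathcal D|$ gives $E\le\Psi$ for large $X$, which is the first assertion.

For the second assertion take $V=c\mathcal L(X)$. As $\mathcal L$ is eventually increasing, every sufficiently large $T\le X$ for which (2) fails lies in $\mathcal E$. By (12), the logarithmic measure of these $T$ is at most $(c^2/2+o(1))\log X$. ∎

## References

[1] C. Aistleitner, *Lower bounds for the maximum of the Riemann zeta function along vertical lines*, Math. Ann. **365** (2016), 473–496.

[2] L.-P. Arguin and E. Bailey, *Lower bounds for the large deviations of Selberg's central limit theorem*, arXiv:2403.19803.

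[3] L.-P. Arguin and N. Creighton, *Lower bounds for the large deviations and moments of the Riemann zeta function on the critical line*, arXiv:2603.01711.

[4] R. Balasubramanian and K. Ramachandra, *On the frequency of Titchmarsh's phenomenon for $\zeta(s)$, III*, Proc. Indian Acad. Sci. **86** (1977), 341–351.

[5] A. Bondarenko and K. Seip, *Large greatest common divisor sums and extreme values of the Riemann zeta function*, Duke Math. J. **166** (2017), 1685–1701.

[6] A. Bondarenko and K. Seip, *Extreme values of the Riemann zeta function and its argument*, Math. Ann. **372** (2018), 999–1015.

[7] R. de la Bretèche and G. Tenenbaum, *Sommes de Gál et applications*, Proc. London Math. Soc. **119** (2019), 104–134.

[8] Z. Dong, Q. Yang, S. Zhao and G.-L. Zhou, *Small values of zeta and $L$-functions for $1/2<\sigma\le1$*, arXiv:2612.28127.

[9] D.W. Farmer, S.M. Gonek and C.P. Hughes, *The maximum size of $L$-functions*, J. Reine Angew. Math. **609** (2007), 215–236.

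[10] J. Friedman and J.-P. Tillich, *Generalized Alon–Boppana theorems and error-correcting codes*, SIAM J. Discrete Math. **19** (2005), 700–718.

[11] H.L. Montgomery, *Extreme values of the Riemann zeta function*, Comment. Math. Helv. **52** (1977), 511–518.

[12] M. Navon and A. Samorodnitsky, *Linear programming bounds for codes via a covering argument*, Discrete Comput. Geom. **41** (2009), 199–207.

[13] K. Soundararajan, *Extreme values of zeta and $L$-functions*, Math. Ann. **342** (2008), 467–486.

[14] K. Soundararajan, *Moments of the Riemann zeta function*, Ann. of Math. **170** (2009), 981–993.

[15] K. Soundararajan, *The distribution of values of zeta and $L$-functions*, arXiv:2112.03389.
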